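\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
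\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\title[Anisotropic boundary regularity]{Complete boundary regularity for anisotropic minimizing hypercurrents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $m$-dimensional current in $\R^{m+1}$ which minimizes an elliptic anisotropic energy of class $C^2$ is regular at every point of a multiplicity-one $C^{1,\alpha}$ boundary. This extends the theorem of Hardt and Simon from area to general integrands. For almost minimizers with $C^1$ boundary, we prove that every boundary blowup is flat and that the density exists.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
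\tableofcontents

\section{Introduction}

Hardt and Simon \cite{HS} proved that an area-minimizing $m$-current in $\R^{m+1}$ is regular at each point of its boundary, provided the boundary has multiplicity one and is of class $C^{1,\alpha}$. Near such a point the current is either a hypersurface with boundary (the one-sided case), or a minimal hypersurface which passes through the boundary and loses one unit of multiplicity there (the two-sided case). Steinbr\"uchel \cite{St} extended the result to Riemannian manifolds. The monotonicity formula enters the proof twice: it makes blowups conical, and its error term drives the decay estimate at two-sided points.

No such formula is available for a general anisotropic energy. In the interior, Schoen, Simon, and Almgren \cite{SSA} nevertheless showed that the singular set of a minimizer is $\cH^{m-2}$-null, while Morgan \cite{Mo} showed that singularities occur already for $m=3$. At the boundary, regularity has been known under a supporting hyperplane condition, by Hardt \cite{Ha}, and at points of density close to $1/2$, by Lin \cite{Li} and Duzaar and Steffen \cite{DS}. Recently, Novack and Resende \cite[Theorem 1.1]{NR} proved that for integrands of class $C^{2,\mathrm{Dini}}$, an almost minimizer has at each boundary point \emph{at least one} blowup of the form $Q\cur{\Pi^+}-(Q-1)\cur{-\Pi^+}$, where $\Pi^+$ is a half-hyperplane. For minimizers, $Q=1$ gives regularity by \cite{DS}. The case $Q>1$, and with it full boundary regularity, is left open in \cite[Remark 1.4]{NR}.

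Our main result settles this problem in every dimension. Definitions are given in Section \ref{sec:notation}; the integrand may depend on the point and need not be even.

\begin{theorem}[Complete boundary regularity]\label{thm:A}
Let $m\ge1$, $\alpha\in(0,1)$, and let $F$ be an elliptic integrand of class $C^2$. Let $T$ be an $\bF$-minimizer in $\bB_1\subset\R^{m+1}$ with $\partial T=\cur{\Gamma}$, where $\Gamma$ is an oriented embedded $(m-1)$-dimensional submanifold of class $C^{1,\alpha}$ containing $0$. Then there are $\beta>0$ and a neighborhood of $0$ in which one of the following holds:
\begin{enumerate}[\upshape (i)]
\item $T=\cur{M^+}$, where $M^+$ is an embedded $C^{1,\beta}$ hypersurface with boundary $\Gamma$;
\item $T=Q\cur{M^+}+(Q-1)\cur{M^-}$ for an integer $Q\ge2$, where $M^\pm$ are the two parts into which $\Gamma$ divides an oriented, embedded, $\bF$-minimizing $C^{1,\beta}$ hypersurface $M\supset\Gamma$ without boundary.
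\end{enumerate}
\end{theorem}

In the setting of \cite{NR}, where the hypotheses are much weaker, we replace ``at least one blowup'' by ``every blowup'' and remove the Dini condition. (We take the differentiable boundary of \cite{NR} to be of class $C^1$.)

\begin{theorem}[Every blowup is flat]\label{thm:B}
Let $m\geq1$, let $F$ be an elliptic integrand, and let $T$ be an $(\bF,\omega)$-minimizer in $\bB_1$ with $\partial T=\cur\Gamma$, where $\Gamma$ is an oriented embedded $C^1$ submanifold containing $0$. Then there is an integer $Q\ge1$ such that every sequence $r_j\to0$ has a subsequence along which
\[
T_{0,r_j}\to Q\cur{\Pi^+}-(Q-1)\cur{-\Pi^+}
\]
for some half-hyperplane $\Pi^+$; here $\pm\Pi^+$ are oriented to have boundary $T_0\Gamma$. Moreover, the density of $T$ at $0$ exists and equals $Q-\frac12$.
\end{theorem}

We do not assert in Theorem \ref{thm:B} that $\Pi^+$ is independent of the sequence. In Theorem \ref{thm:A} it is, of course. As for area, a connected boundary has no two-sided points.

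\begin{corollary}\label{cor:connected}
Let $m\ge2$, let $F$ be an autonomous elliptic integrand, and let $T$ be a compactly supported $\bF$-minimizer in $\R^{m+1}$ with $\partial T=\cur\Gamma$, where $\Gamma$ is compact, connected, and of class $C^{1,\alpha}$. Then alternative {\upshape(i)} holds at every point of $\Gamma$. In particular, if $m=2$ and $F$ is smooth, then $\spt T$ is a compact embedded surface with boundary $\Gamma$.
\end{corollary}

\begin{remark}[Smoother data and higher multiplicity]
If $F$ and $\Gamma$ are smooth, Schauder theory shows that the hypersurfaces in Theorem \ref{thm:A} are smooth. If $\partial T=P\cur\Gamma$, White's decomposition \cite{W1} writes $T$ locally as a sum of $P$ minimizers with boundary $\cur\Gamma$, as noted in \cite{NR}, and Theorem \ref{thm:A} applies to each of them.
\end{remark}

\begin{remark}[Flatness at one scale is not enough]\label{rem:enneper}
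Half of Enneper's surface is area minimizing and is bounded by a line \cite{W2}. All its boundary points are one-sided, but its blowdown is $2\cur{\Pi^+}-\cur{-\Pi^+}$. Thus closeness to a two-sided cone at a single scale does not force (ii), even for area. One also needs information at smaller scales, which in \cite{HS} is supplied by the monotonicity formula.
\end{remark}

\subsection{Outline of the proof}
We straighten $\Gamma$ to a subspace $L$ and pass to the universal cover of $\R^{m+1}\setminus L$, on which the polar angle $\theta$ about $L$ is single valued. There $T$ becomes the boundary of one minimizing set $E$. This set is \emph{nested}: it contains its own rotation by $-2\pi$.

\subsubsection{Quantization of the angular width}
Let $\theta^+(r)$ be the largest angle reached by $E$ within distance $r$ of the origin, and $\theta^-(r)$ the smallest angle reached by its complement. The width $\theta^+(r)-\theta^-(r)$ is monotone in $r$ by definition, and it is our substitute for the mass ratio. A barrier shows that it is finite. A Hopf lemma shows that every blowup of $E$ contains the sector of opening $\pi$ just below $\theta^+(0+)$ and misses the one just above $\theta^-(0+)$. For a nested set this is possible only if the limiting width is $2\pi(Q-1)$ for an integer $Q$ and the blowup is flat.

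\subsubsection{Decay and collapse of the sheets}
By a Harnack inequality, the excess of the width over $2\pi(Q-1)$ decays like a power $r^{\beta_0}$. The excess is also nonnegative at all scales, which is what fails in Remark \ref{rem:enneper}. Together these facts force the two extreme sheets of $T$ to lie within $Cr^{1+\beta_0}$ of each other. Their difference is a nonnegative solution of a linear equation in a region which is asymptotically a halfspace, and such a solution cannot decay that fast unless it vanishes. Hence the sheets coincide. The width is then at least $2\pi(Q-1)$ at all nearby boundary points too, and the decay at those points gives regularity.

\subsubsection{Almost minimizers}
Here $T$ may spiral around $L$, and the width has to be measured one scale at a time. It is then no longer monotone. We show by compactness that it still cannot increase through a value outside $2\pi\Z$ after a long stay below that value, uniformly in the number of sheets. This yields both the mass ratio bounds and Theorem \ref{thm:B}.

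\subsection{Further discussion}
The polar angle, the maximum principle at its extreme values, and the use of a Hopf lemma to merge sheets all come from \cite{HS}. From \cite{NR} we take three ideas: trapping the angle with a thin convex barrier, finding the extreme half-hyperplanes in a blowup, and excluding wedges by strict convexity. A related tilting argument for graphs is due to Du, Mooney, Yang, and Zhu \cite{DMYZ}. The removal of a touching hyperplane followed by a blowdown, in Lemma \ref{lem:plane} and Proposition \ref{prop:sector}, parallels Yang's proof of the anisotropic halfspace theorem \cite{Ya}. Covering spaces were used in Plateau's problem by Brakke \cite{Br} and by Amato, Bellettini, and Paolini \cite{ABP}. The decay argument is modeled on Krylov's boundary estimate \cite{Kr} and on Savin's Harnack inequality for flat solutions \cite{Sa}. What is new is the use of the width of a nested set in place of the density. The proofs rely only on standard interior theory, recalled in Section \ref{sec:interior}, and not on earlier boundary results.

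\section{Notation and background}\label{sec:notation}

We write $x=(x',x_{m+1})\in\R^m\times\R$, and also $x=(y,z)\in\R^{m-1}\times\R^2$ with $z=\rho e^{i\theta}$. If $m=1$, the variable $y$ is absent. Balls in $\R^{m+1}$ and $\R^m$ are denoted by $\bB_r(x)$ and $B_r(x')$. We set
\[
L=\{z=0\},\qquad \bC_r=\{|y|<r,\ \rho<r\}.
\]
The half-hyperplane at angle $a$ is $H_a$, oriented by the normal in the direction of increasing $\theta$, and $L$ is oriented so that $\partial\cur{H_a}=\cur L$.

For currents and sets of finite perimeter see \cite{Fe,Si,Ma}. We identify an integer rectifiable $m$-current $T$ with the vector measure $\nu_T\|T\|$, where $\nu_T$ is its unit normal. The sign is chosen so that the boundary of the $(m+1)$-current with multiplicity $f$ is $-Df$. The image of $T$ under $x\mapsto x/r$ is $T_{0,r}$.

\subsection{Anisotropic integrands and minimizers}

\begin{definition}
An \emph{elliptic integrand} on an open set $U$ is a continuous function $F:U\times\R^{m+1}\to[0,\infty)$ such that each $F(x,\cdot)$ is positively one-homogeneous, is positive and $C^2$ away from the origin, and has $D^2_\nu F(x,\nu)$ positive definite on $\nu^\perp$. It is \emph{of class $C^2$} if it is $C^2$ on $U\times(\R^{m+1}\setminus\{0\})$, and \emph{autonomous} if it does not depend on $x$.
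\end{definition}

Each $F(x,\cdot)$ is subadditive, strictly so on linearly independent vectors. Also $D_\nu F(x,\xi)\cdot\nu\le F(x,\nu)$, with equality exactly when $\nu$ is a nonnegative multiple of $\xi$. We put $\bF(T;A)=\int_AF(x,\nu_T)\,d\|T\|$ and $P_F(E;A)=\int_{A\cap\partial^*E}F(x,\nu_E)\,d\cH^m$.

\begin{definition}
Let $\omega\geq0$ be nondecreasing with $\omega(0+)=0$. An integer rectifiable $m$-current $T$ of locally finite mass is an \emph{$(\bF,\omega)$-minimizer} in $U$ if
\[
\bF(T;V)\le\bF(T+X;V)+\omega(r)\bM(X)
\]
whenever $X$ is integer rectifiable, $\partial X=0$, $\spt X\subset V\Subset U$, and $\operatorname{diam}\spt X\le r$. It is an \emph{$\bF$-minimizer} if $\omega=0$. A set $E$ is \emph{$(F,\eps)$-minimizing} in an open set $\Omega$ if
\[
P_F(E;V)\le P_F(E';V)+\eps\big(P(E;V)+P(E';V)\big)\quad\text{whenever }E\triangle E'\Subset V\Subset\Omega,
\]
and \emph{$F$-minimizing} if this holds with $\eps=0$.
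\end{definition}

Throughout, $\cK$ is a family of autonomous elliptic integrands that is compact in $C^2(\mathbb S^m)$ and invariant under composition with orthogonal maps. We fix $\Lambda\ge1$ such that, on $\mathbb S^m$, all members of $\cK$ and their tangential Hessians lie between $\Lambda^{-1}$ and $\Lambda$. Unless stated otherwise, constants depend only on $m$, $\alpha$, and $\cK$.

\begin{definition}
An integrand $G$ belongs to $\cG(\kappa)$ if it is of class $C^2$ off $L$ and, for $x\notin L$ and $|\nu|=1$,
\[
G(x,\cdot)\in\cK,\qquad |D_xG|+|D_xD_\nu G|+\rho\,|D^2_xG|\le\kappa\rho^{\alpha-1}.
\]
\end{definition}

This class is invariant under rotations about $L$ and translations along $L$. If $G\in\cG(\kappa)$, then $G(r\,\cdot,\cdot)\in\cG(\kappa r^\alpha)$. If $G_j\in\cG(\kappa_j)$ with $\kappa_j\to0$, a subsequence converges locally uniformly off $L$ to a member of $\cK$.

\subsection{The covering space}
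Let $\cX=\{(y,\rho,\theta):y\in\R^{m-1},\ \rho>0,\ \theta\in\R\}$, and set
\[
\bp(y,\rho,\theta)=(y,\rho e^{i\theta}),\qquad \tau(y,\rho,\theta)=(y,\rho,\theta+2\pi),\qquad \cX_r=\bp^{-1}(\bC_r).
\]
The metric and the integrands are pulled back to $\cX$ by $\bp$, so all local Euclidean results hold there. We use Cartesian coordinates on the sector $\{|\theta|<\pi\}$. The dilation of $E\subset\cX$ by the factor $1/r$ is $E/r$. We call $E$ \emph{nested} if $\tau^{-1}E\subset E$.

\subsection{Interior theory}\label{sec:interior}
We use four standard facts. The first two follow from the usual comparison arguments; see \cite[Chapters 16 and 21]{Ma} and \cite[Lemma 2.8, Theorem 2.9]{DM}. The third is the interior $\eps$-regularity theorem \cite{SS,DS,Fi}. For the fourth see \cite[Theorems 8.17, 8.18, 8.20, 8.24]{GT}.

\smallskip\noindent
{\bf(I1)} \emph{Density estimates.} Let $(2\Lambda)^{-1}\le G\le2\Lambda$ on unit vectors, and let $E$ be $(G,\eps)$-minimizing in $\Omega$ with $\eps\le(4\Lambda)^{-1}$. Then $E$ has an open representative, which we always use, such that $\partial E$ is the support of the perimeter measure. Write $E^c=\Omega\setminus\overline E$. If $x\in\partial E$ and $\bB=\bB_r(x)\Subset\Omega$, then
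\[
\min\{|E\cap\bB|,|E^c\cap\bB|\}\ge cr^{m+1},\qquad cr^m\le P(E;\bB)\le Cr^m.
\]

\smallskip\noindent
{\bf(I2)} \emph{Compactness.} Let $E_j$ be $(G_j,\eps_j)$-minimizing, with $\eps_j\to0$ and $G_j\to F_0\in\cK$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to an $F_0$-minimizing set $E$. Limits of points of $\overline{E_j}$ lie in $\overline E$, and each compact subset of $E$ eventually lies in $E_j$. The same holds for the complements.

\smallskip\noindent
{\bf(I3)} \emph{Regularity.} There is $\gamma\in(0,1)$ with the following property. In (I2), let $\eps_j=0$, let $G_j$ be of class $C^2$ with $G_j(x,\cdot)\in\cK$, and let $D_xG_j,D_xD_\nu G_j\to0$ locally uniformly. Suppose that $E$ agrees with $\{x_{m+1}<0\}$ near $\overline U\times\{0\}$, where $U\subset\R^m$ is bounded and open. Then for some $t>0$ and all large $j$, the set $E_j\cap(U\times(-t,t))$ is the subgraph of a function $h_j$, and $h_j\to0$ in $C^{1,\gamma}(\overline U)$.

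\smallskip\noindent
{\bf(I4)} \emph{Harnack inequalities.} Let the subgraph of $h\in C^1$ be $G$-minimizing, where $G$ is of class $C^2$, $G(x,\cdot)\in\cK$, and $|\nabla h|\le1$. Put $\Psi(x',t,p)=G((x',t),(-p,1))$. Then $\dive\Psi_p(x',h,\nabla h)=\Psi_t(x',h,\nabla h)$ weakly. Subtracting $\dive[\Psi_p(x',h,0)]$ from both sides, we get
\begin{equation}\label{eq:one}
\dive(\mathsf A\nabla h)=\mathsf f,\qquad |\mathsf f|\le C\sup\big(|D_xG|+|D_xD_\nu G|\big),
\end{equation}
with $\mathsf A$ uniformly elliptic. The difference $w$ of two such functions solves
\begin{equation}\label{eq:two}
\dive(\mathsf A\nabla w+\mathsf bw)=\mathsf b\cdot\nabla w+\mathsf dw,
\end{equation}
where now $\mathsf A,\mathsf b,\mathsf d$ are the averages of $\Psi_{pp},\Psi_{pt},\Psi_{tt}$ along the segment joining the two solutions. On compact subsets of a connected domain, a solution $h\le0$ of \eqref{eq:one} satisfies $\sup|h|\le C(\inf|h|+\sup|\mathsf f|)$. A solution $w\ge0$ of \eqref{eq:two} satisfies $\sup w\le C\inf w$ and interior H\"older estimates. In particular, two ordered solutions that touch are equal.

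\section{Preliminary results}

\subsection{Straightening the boundary}\label{sec:straight}
After a rotation, $\Gamma=\{z=\psi(y)\}$ near $0$, with $\psi(0)=0$ and $D\psi(0)=0$. Replacing $T$ by $-T$ and $F(x,\nu)$ by $F(x,-\nu)$ if necessary, we assume that the orientations of $\Gamma$ and $L$ agree. Let $\Phi$ be a local $C^1$ diffeomorphism with $\Phi(y,0)=(y,\psi(y))$ and $D\Phi(0)=\mathrm{Id}$. Then $\Phi^{-1}_\#T$ has boundary $\cur L$ near $0$, and it is a $(\bG,C\omega(C\,\cdot))$-minimizer for the elliptic integrand
\[
G(x,\nu)=F\big(\Phi(x),\operatorname{cof}D\Phi(x)\,\nu\big).
\]

For Theorem \ref{thm:B} we take $\Phi(y,z)=(y,z+\psi(y))$, and we let $\cK$ be the orbit of $F_0=F(0,\cdot)=G(0,\cdot)$ under the orthogonal group.

For Theorem \ref{thm:A} we fix an even mollifier $\zeta$ on $\R^{m-1}$ and take
\[
\Phi(y,z)=\Big(y,\ z+\int\psi(y-\rho\xi)\zeta(\xi)\,d\xi\Big).
\]
Put the first derivative on $\psi$ and any further ones on $\zeta$. Since $\int\xi\zeta=0$ and $D\psi\in C^{0,\alpha}$, this gives
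\[
|D\Phi(y,z)-D\Phi(y,0)|\le C\rho^\alpha,\qquad |D^k\Phi|\le C\rho^{1+\alpha-k}\quad(k=2,3),
\]
with $C$ depending on $\psi$. Hence $\Phi\in C^{1,\alpha}$. Let $\cK$ consist of the orbits of $F(x,\cdot)$ and $G(x,\cdot)$ for $x$ in a small closed ball about $0$. By the chain rule, $G\in\cG(\kappa)$ near $0$ for some $\kappa$, and a dilation makes $\kappa$ as small as we wish.

\subsection{Lifting to the cover}

\begin{lemma}\label{lem:lift}
Let $T$ be a $(\bG,\omega)$-minimizer of finite mass in $\bC_2$ with $\partial T=\cur L$. Assume that $(2\Lambda)^{-1}\le G\le2\Lambda$ on unit vectors and that $\omega(6)\le(4\Lambda)^{-1}$. Then there is a nested set $E\subset\cX_2$ such that:
\begin{enumerate}[\upshape(i)]
\item $T=\bp_\#\partial\cur E$ off $L$, and $\nu_E=\nu_T\circ\bp$ a.e.\ on $\partial^*E$;
\item $E$ is $(G,\omega(3r))$-minimizing in $\cX_r$ for each $r\le2$;
\item over each compact subset of $\bC_2\setminus L$, $\{\theta<-N\}\subset E\subset\{\theta<N\}$ for some $N$.
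\end{enumerate}
\end{lemma}

\begin{proof}
Since $T-\cur{H_0}$ is a cycle in $\bC_2$, it equals $-Df$ for some $f\in BV(\bC_2;\Z)$; see \cite[\S27]{Si}. Define
\begin{equation}\label{eq:u}
u=f\circ\bp-\lfloor\theta/2\pi\rfloor,\qquad E=\{u\ge1\}.
\end{equation}
Then $-Du$ is the pullback of $T$, and $u\circ\tau=u-1$. Thus $\{u\ge k+1\}=\tau^{-k}E$, and $E$ is nested. By the coarea formula, $Du=\sum_kD1_{\tau^{-k}E}$ and $|Du|=\sum_k|D1_{\tau^{-k}E}|$. This is (i). As $\|T\|(L)=0$, it follows that $\bG(T;\bC_r)=P_G(E;\cX_r)<\infty$.

Let $E\triangle E'\Subset V\Subset\cX_r$ and $X=\partial\bp_\#(\cur{E'}-\cur E)$. Then $\bM(X)\le P(E;V)+P(E';V)$. By subadditivity, $\bG(T+X;\bC_r)\le P_G(E';\cX_r)$. This proves (ii).

For (iii) it suffices to consider $K=\{|y|\le s,\ s'\le\rho\le s\}$ with $0<s'<s<2$. Since $E$ has finite perimeter, (I1) shows that $\theta$ is bounded on $\partial E\cap\bp^{-1}K$. For large $N$, each of the connected sets $\bp^{-1}K\cap\{\pm\theta\geq N\}$ therefore lies in $E$ or in $E^c$. The identity $u\circ\tau^k=u-k$ decides which.
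\end{proof}

\begin{definition}[Extreme angles and flat cones]
For a set $E$ as in (I1), put
\[
\theta_E^+(r)=\sup_{E\cap\cX_r}\theta,\qquad \theta_E^-(r)=\inf_{E^c\cap\cX_r}\theta .
\]
For $a\in\R$ and an integer $Q\ge1$, put
\[
\cC(a,Q)=\{\theta<a-2\pi(Q-1)\}\cup\bigcup_{k=0}^{Q-2}\{a-(2k+1)\pi<\theta<a-2k\pi\}.
\]
\end{definition}

We have $\theta^-_E\le\theta^+_E$, and $\pm\theta_E^\pm$ are nondecreasing in $r$. The boundary of $\cC(a,Q)$ projects to $Q\cur{H_a}-(Q-1)\cur{H_{a+\pi}}$.

Replacing $E$ by the image of $E^c$ under $\theta\mapsto-\theta$ preserves nestedness, and it preserves minimality for an integrand of the same class. It exchanges $\theta^+$ with $-\theta^-$. Every statement about $E$ and $\theta^+$ therefore has a counterpart about $E^c$ and $\theta^-$, which we use without further comment.

\section{Barriers and a Hopf lemma}

\subsection{Maximum principles}
The following notion is a variant of White's $(m,h)$ sets \cite{W3}. Let $\Lambda_0=(m+1)\Lambda^2$.

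\begin{definition}
A relatively closed subset $A$ of an open set in $\cX$ is \emph{$\kappa$-saddle} if the following holds. Whenever $g\in C^2$ and $g|_A$ has a local maximum at a point where $\nabla g\ne0$ and $D^2g\ge-\lambda\,\mathrm{Id}$, with $\lambda\ge0$, we have at that point
\begin{equation}\label{eq:saddle}
D^2g[\xi,\xi]\le\Lambda_0\big(\lambda+\kappa\rho^{\alpha-1}|\nabla g|\big)\qquad\text{for all unit vectors }\xi\perp\nabla g.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:saddle}
If $E$ is $G$-minimizing with $G\in\cG(\kappa)$, then $\overline E$ and $\overline{E^c}$ are $\kappa$-saddle.
\end{lemma}

\begin{proof}
It suffices to treat $\overline E$. Let $x_0$ be the maximum point. Subtracting $g(x_0)+|x-x_0|^4$, we may assume that the maximum is strict and equal to zero. Put $n=\nabla g/|\nabla g|$ and $Y=D_\nu G(x,n)$.

Suppose $\dive Y(x_0)>0$, and take a small ball $\bB$ about $x_0$ on which $\dive Y>0$. For small $t>0$, the open set $E_t=E\cap\bB\cap\{g>-t\}$ is nonempty and compactly contained in $\bB$. For a.e.\ such $t$, the divergence theorem gives
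\[
0<\int_{E_t}\dive Y\le P_G(E;\bB\cap\{g>-t\})-\int_{E\cap\bB\cap\{g=-t\}}G(x,n)\,d\cH^m=P_G(E;\bB)-P_G(E\setminus E_t;\bB).
\]
This contradicts minimality. So $\dive Y(x_0)\le0$, and with $\mathsf B=D_\nu^2G(x_0,n)$ we obtain
\[
\tr(\mathsf BD^2g)\le(m+1)\kappa\rho^{\alpha-1}|\nabla g|.
\]
Since $\mathsf B\ge\Lambda^{-1}\xi\otimes\xi$, $\tr\mathsf B\le m\Lambda$, and $D^2g+\lambda\,\mathrm{Id}\ge0$, the left side is at least $\Lambda^{-1}D^2g[\xi,\xi]-m\Lambda\lambda$.
\end{proof}

The next lemma is essentially known \cite{SW,DM,NR,Ya}. We include a proof because our integrands are only $C^2$.

\begin{lemma}[Touching a hyperplane]\label{lem:plane}
Let $E$ be $F_0$-minimizing in $\Omega$, with $F_0\in\cK$. Suppose that $E\subset\{x_{m+1}<0\}$, that $\Pi=\Omega\cap\{x_{m+1}=0\}$ is connected, and that $\overline E$ meets $\Pi$. Then $E$ agrees with $\{x_{m+1}<0\}$ in a neighborhood of $\Pi$.
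\end{lemma}

\begin{proof}
We first show that $\Pi\subset\overline E$. Otherwise there is an open disk in $\Pi\setminus\overline E$ whose boundary meets $\overline E$. We may take it to be $B_r(0)$, with $r$ so small that $B_{2r}\times(-2r,2r)\Subset\Omega$. Fix $k>2\Lambda_0$, and consider
\[
g=x_{m+1}+t\big(|x'|^{-k}-r^{-k}\big)\quad\text{on}\quad\overline E\cap\{r/2\le|x'|\le2r,\ x_{m+1}\ge-r\}.
\]
Its maximum is nonnegative. For small $t>0$, $g$ is negative where $|x'|\in\{r/2,2r\}$ or $x_{m+1}=-r$, so the maximum is a local maximum on $\overline E$. There $D^2g\ge-\lambda\,\mathrm{Id}$ with $\lambda=tk|x'|^{-k-2}$. For small $t$, a unit vector $\xi\perp\nabla g$ in the span of $x'$ and $e_{m+1}$ satisfies $D^2g[\xi,\xi]\ge(k+1)\lambda/2$. This contradicts \eqref{eq:saddle}.

By (I1), the trace of $1_E$ on $\Pi$ from below is now $1$ almost everywhere. So $E_*=\{x_{m+1}<0\}\setminus E$ has trace $0$, and as measures
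\[
P_{F_0}(E;\cdot)=P_{F_0}(\{x_{m+1}<0\};\cdot)+P_{F_0}(E_*^c;\cdot).
\]
If $E'$ is a competitor for $E_*^c$, then $E'\cap\{x_{m+1}<0\}$ is a competitor for $E$, and its energy is at most the sum of the energies of $E'$ and of the halfspace. Hence $E_*^c$ is $F_0$-minimizing, that is, $E_*$ minimizes $F_0(-\,\cdot)$. If the closure of its open representative met $\Pi$, the argument above would give it trace $1$. So that closure misses $\Pi$.
\end{proof}

\subsection{Barrier construction}
Set $\mu=6\Lambda_0/\alpha$, and fix $\delta\in(0,1/32]$ with $\mu\delta^\alpha\le1/4$. One more smallness condition on $\delta$, depending only on $m$ and $\Lambda$, is imposed in \eqref{eq:massiter}. Put
\[
K_r=\cX_r\cap\{\rho>\delta r/2\}.
\]

\begin{lemma}\label{lem:barrier}
Let $A$ be $\kappa$-saddle, let $s\in(0,1]$ with $s\ge\kappa$, and let $\ell$ be a linear function of $z$ with $1\le|\nabla\ell|\le2$. Then the restriction to $A$ of
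\[
g=\ell(z)+s\big(\mu\rho^{1+\alpha}-|y-y_0|^2\big)
\]
has no local maximum at a point with $\rho\le\delta$ and $|y-y_0|\le1/4$.
\end{lemma}

\begin{proof}
At such a point, $1/2\le|\nabla g|\le3$ and $D^2g\ge-2s\,\mathrm{Id}$. The $z$-plane contains a unit vector $\xi\perp\nabla g$, and for this vector
\[
D^2g[\xi,\xi]\ge s\mu\alpha\rho^{\alpha-1}=6s\Lambda_0\rho^{\alpha-1}>\Lambda_0\big(2s+3\kappa\rho^{\alpha-1}\big).\qedhere
\]
\end{proof}

The next result is a quantitative version of \cite[Theorem 5.5]{NR} which allows curved boundaries.

\begin{proposition}[Trapping]\label{prop:trap}
If $E$ is nested and $G$-minimizing in $\cX_1$, with $G\in\cG(1)$, then
\[
\theta_E^+(3/4)\le\sup_{E\cap K_1}\theta+\pi/2.
\]
\end{proposition}

\begin{proof}
Let $c>\sup_{E\cap K_1}\theta$ and $|y_0|<3/4$. The set $A=\overline E\cap\{\theta\ge c,\ |y-y_0|\le1/4\}$ lies in $\{\rho\le\delta/2\}$. Consider on $A$ the function
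\[
g=-\rho\cos(\theta-c)+\mu\rho^{1+\alpha}-|y-y_0|^2.
\]
We have $g\le2\rho$, and $g<0$ where $\theta=c$ or $|y-y_0|=1/4$. Since $E$ is nested and $g\circ\tau=g$, the supremum of $g$ over $A$ equals its supremum over $A\cap\{\theta\le c+2\pi\}$. If it were positive, it would therefore be attained at a local maximum of $g$ on $\overline E$, contrary to Lemma \ref{lem:barrier}. So $g\le0$ on $A$.

Taking $y=y_0$, we conclude that $\cos(\theta-c)>0$ at every point of $\overline E\cap\cX_{3/4}$ with $\theta\ge c$. A point violating the proposition would allow the choice $c=\theta-\pi/2$, which is a contradiction.
\end{proof}

\subsection{Hopf lemma and Harnack inequality}
Let $\Sigma=\{|y|\le1/2,\ \rho=\delta\}\subset\cX$.

\begin{lemma}[Hopf lemma]\label{lem:hopf}
Let $A\subset\{\theta\le a\}$ be $\kappa$-saddle in $\cX_1$, and put $t=a-\sup_{A\cap\cX_\delta}\theta$. If $8t+4\kappa<1/2$, then $A\cap\Sigma$ contains a point with $\theta\ge a-8t-4\kappa$.
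\end{lemma}

\begin{proof}
Assume $a=0$. If the claim fails, there is $\sigma\in(8t+4\kappa,1/2]$ such that $\theta\le-\sigma$ on $A\cap\Sigma$. Let $s=\sigma/4>\kappa$ and $|y_0|<\delta$, and consider
\[
g=\rho\sin\theta+s\big(\rho\cos\theta+\mu\rho^{1+\alpha}-|y-y_0|^2\big)\quad\text{on}\quad A\cap\{\theta\ge-1,\ \rho\le\delta,\ |y-y_0|\le1/4\}.
\]
On this set, $g\le\rho(\sin\theta+2s)-s|y-y_0|^2$. Hence $g\le0$ where $\theta=-1$, where $\rho=\delta$, and where $|y-y_0|=1/4$, and $\limsup g\le0$ as $\rho\to0$. By Lemma \ref{lem:barrier}, $g\le0$ on the whole set. At $y=y_0$ this gives $\tan\theta\le-s$. Therefore $\theta\le-s/2=-\sigma/8<-t$ on $A\cap\cX_\delta$, contrary to the definition of $t$.
\end{proof}

\begin{lemma}[Harnack inequality for the angle]\label{lem:harnack}
There is $c_0\in(0,1)$ with the following property. Let $E\subset\{\theta<a\}$ be $G$-minimizing in $\cX_1$, with $G\in\cG(\kappa)$. Let $0<s\le c_0$ and $\kappa\le c_0s$. If the point $(y,\rho,\theta)=(0,\delta,a-s)$ is not in $E$, then $\theta_E^+(\delta)\le a-c_0s$.
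\end{lemma}

\begin{proof}
Otherwise there are counterexamples $E_j$ with $a=0$, $s_j\to0$, $\kappa_j=o(s_j)$, and $\theta^+_{E_j}(\delta)=o(s_j)$. Lemma \ref{lem:hopf} gives points $x_j\in\overline{E_j}\cap\Sigma$ with $\theta(x_j)=o(s_j)$. A subsequential limit of $E_j$ lies in $\{\theta<0\}$, and its closure meets $\{\theta=0\}$. By Lemma \ref{lem:plane}, applied in the sector $\{|\theta|<1\}$, the limit agrees with $\{\theta<0\}$ near $\{\theta=0\}$.

By (I3), in a fixed slab over $U=\{|y|<3/4,\ \delta/2<x_m<2\delta\}$, the set $E_j$ is the subgraph of a function $h_j\le0$. We have $|h_j(x_j')|=o(s_j)$, and $h_j$ solves \eqref{eq:one} with right side $O(\kappa_j)$. By (I4), $h_j=o(s_j)$ locally uniformly in $U$. The point $(0,\delta,-s_j)$ has height $-\delta\sin s_j$, so it belongs to $E_j$ for large $j$. This is a contradiction.
\end{proof}

\section{Quantization and decay of the angular width}

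\subsection{Identification of the blowup}

\begin{proposition}\label{prop:sector}
Let $E_j$ be $G_j$-minimizing in $\cX_{R_j}$, where $R_j\to\infty$, $G_j\in\cG(\kappa_j)$, and $\kappa_j\to0$. Suppose that $E_j\to E$ and that $\theta^+_{E_j}(R)\to a\in\R$ for every $R>0$. Then
\[
\{a-\pi<\theta<a\}\subset E\subset\{\theta<a\}.
\]
\end{proposition}

\begin{proof}
The set $E$ is $F_0$-minimizing in $\cX$ for some $F_0\in\cK$, and the second inclusion is clear. Lemma \ref{lem:hopf} gives points of $\overline{E_j}\cap\Sigma$ whose angles tend to $a$. By Lemma \ref{lem:plane}, $E$ agrees with $\{\theta<a\}$ near $\{\theta=a\}$. Consequently $A=\overline{E^c}\cap\{\theta<a\}$ is closed in $\cX$ and relatively open in $\overline{E^c}$, so it is $0$-saddle. Let $b=\sup_A\theta$. We must show that $b\le a-\pi$, so suppose $b>a-\pi$.

\step{Step one: a blowdown has a wedge as a component.} Along a subsequence of integers $i\to\infty$, we have $E/i\to\hat E\subset\{\theta<a\}$. The closure of $\hat E$ contains $\{\theta=a\}$, so $\hat E$ also agrees with $\{\theta<a\}$ near that half-hyperplane. Lemma \ref{lem:hopf}, applied to $A/i$, gives points $x_i\in A/i$ converging to a point $\hat x\in\overline{\hat E^c}$ with $\theta(\hat x)=b$.

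If $b=a$, then by (I3) the set $E/i$ is a subgraph in a fixed neighborhood of $\hat x$. The graph must be $\{\theta=a\}$, which lies in $\partial(E/i)$. This puts $x_i$ in $E/i$, which is false. Hence $b<a$, and $\hat E$ contains the wedge $\{b<\theta<a\}$. By Lemma \ref{lem:plane}, applied to $\hat E^c$ in a thin sector about $\{\theta=b\}$, both faces of the wedge belong to $\partial^*\hat E$.

\step{Step two: cutting the wedge.} Let $\nu_a,\nu_b$ be the outer unit normals of the faces. They are linearly independent, because $0<a-b<\pi$. Let $\Delta$ be the triangle with vertices $0,e^{ia},e^{ib}$, lifted to the wedge. Remove from $\hat E$ the set $\{|y|<R\}\times(\Delta\cap\{\rho>s\})$, which is relatively compact in $\cX$. The normal to the third side of $\Delta$ pointing into $\Delta$, multiplied by the length of that side, is $\nu_a+\nu_b$. So the energy changes by
\[
\cH^{m-1}(\{|y|<R\})\Big(F_0(\nu_a+\nu_b)-F_0(\nu_a)-F_0(\nu_b)+O(s)+O(1/R)\Big).
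\]
This is negative for small $s$ and large $R$, which contradicts the minimality of $\hat E$.
\end{proof}

\begin{lemma}\label{lem:interval}
Let $b\le a$, and let $E\subset\cX$ be a nested set which contains $\{a-\pi<\theta<a\}$ and misses $\{b<\theta<b+\pi\}$. Then $a-b=2\pi(Q-1)$ for an integer $Q\ge1$. If also $\{\theta<b\}\subset E\subset\{\theta<a\}$, then $E=\cC(a,Q)$ up to a null set.
\end{lemma}

\begin{proof}
By nestedness, $E$ contains all rotations of the first sector by $-2\pi k$ and misses all rotations of the second by $2\pi k$, for $k\ge0$. Choose $k\geq0$ so that $a'=a-2\pi k\in[b,b+2\pi)$. The intervals $(a'-\pi,a')$ and $(b,b+\pi)$ are disjoint only if $a'=b$. In that case the rotated sectors fill $\{b<\theta<a\}$ up to a null set.
\end{proof}

\begin{theorem}[Unique flat blowup]\label{thm:blowup}
Let $E$ be nested and $G$-minimizing in $\cX_1$, with $G\in\cG(\kappa)$, and suppose that $\theta^\pm_E(1)$ are finite. Then there are $a\in\R$ and an integer $Q\ge1$ such that, as $r\searrow0$,
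\[
\theta_E^+(r)\searrow a,\qquad\theta^-_E(r)\nearrow a-2\pi(Q-1),\qquad E/r\to\cC(a,Q).
\]
\end{theorem}

\begin{proof}
The monotone limits $a=\theta^+_E(0+)$ and $b=\theta^-_E(0+)$ exist, and $b\le a$. By Proposition \ref{prop:sector} and its counterpart for $E^c$, every subsequential limit of $E/r$ satisfies all the hypotheses of Lemma \ref{lem:interval}.
\end{proof}

\subsection{Decay of the excess width}

\begin{proposition}\label{prop:decay}
There is $\beta_0\in(0,\alpha]$ with the following property. Let $E$ be as in Theorem \ref{thm:blowup} with $\kappa\le1$, let $Q\ge1$ be any integer, and put
\[
\be(r)=\theta_E^+(r)-\theta_E^-(r)-2\pi(Q-1).
\]
If $\be(1)\le c_0$, then $\be(r)\le Cr^{\beta_0}$ for all $r\le1$.
\end{proposition}

\begin{proof}
We claim that for $r\le1$,
\begin{equation}\label{eq:decaystep}
\be(\delta r)\le\max\{(1-c_0/2)\be(r),\ 2r^\alpha/c_0\}.
\end{equation}
Since $\be$ is nondecreasing, we may assume $\be(r)>2r^\alpha/c_0$. Then $s=\be(r)/2$ satisfies $s\le c_0$ and $\kappa r^\alpha\le c_0s$. Consider the point $x_*=(0,\delta r,\theta_E^+(r)-s)$.

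If $x_*\notin E$, Lemma \ref{lem:harnack} applied to $E/r$ gives $\theta^+_E(\delta r)\le\theta^+_E(r)-c_0s$. If $x_*\in E$, then by nestedness the point $\tau^{1-Q}x_*=(0,\delta r,\theta^-_E(r)+s)$ is not in $E^c$. The counterpart of Lemma \ref{lem:harnack} then gives $\theta^-_E(\delta r)\ge\theta^-_E(r)+c_0s$. In either case \eqref{eq:decaystep} follows.

Choose $\beta_0\le\alpha$ with $\delta^{\beta_0}\ge1-c_0/2$. By induction, $\be(\delta^k)\le2(c_0\delta)^{-1}\delta^{k\beta_0}$, and monotonicity gives the bound for all $r$.
\end{proof}

\section{Boundary regularity}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We straighten the boundary as in Section \ref{sec:straight}, dilate, and let $E$ be the lift given by Lemma \ref{lem:lift}. By Lemma \ref{lem:lift}(iii) and Proposition \ref{prop:trap}, $\theta^\pm_E(3/4)$ are finite. After a further dilation, Theorem \ref{thm:blowup} provides $a$ and $Q$, and we rotate about $L$ so that $a=0$. Set
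\[
E'=\tau^{Q-1}E\supset E,\qquad Z=\partial E\cap\partial E'.
\]
The set $E'$ minimizes the same integrand as $E$. Since $\be(r)\to0$, Proposition \ref{prop:decay} applies after one more dilation and gives
\begin{equation}\label{eq:pinch}
0\le\theta^+_E(r)\le Cr^{\beta_0},\qquad -Cr^{\beta_0}\le\theta^-_{E'}(r)\le0 .
\end{equation}

\step{Step one: $Z$ meets $\cX_r$ for every $r>0$.} In the sector $\{|\theta|<\pi\}$, both $E/r$ and $E'/r$ converge to $\{\theta<0\}$. By (I2) and (I3), for each $\eta\in(0,1)$ there is $r_\eta>0$ such that, in the region
\[
\{x_m>\eta|x'|,\ |x'|<r_\eta,\ |x_{m+1}|<x_m\}
\]
of this sector, $E$ and $E'$ are the subgraphs of functions $h\le\tilde h$. Moreover $|h|/|x'|+|\nabla h|\to0$ as $x'\to0$ in the cone $\{x_m>\eta|x'|\}$, and likewise for $\tilde h$. Let $w=\tilde h-h\ge0$. We first show that
\begin{equation}\label{eq:gap}
w(te_m)\le Ct^{1+\beta_0}\quad\text{for small }t>0.
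\end{equation}
Take $s=C'r^{\beta_0}$, with $C'$ so large that $c_0s>\theta^+_E(r)$ and $c_0s\ge\kappa r^\alpha$. For small $r$ we have $s\le c_0$. Since
\[
\theta^+_E(\delta r)\ge0>\theta^+_E(r)-c_0s,
\]
Lemma \ref{lem:harnack} forces the point $(0,\delta r,\theta_E^+(r)-s)$ to lie in $E$. This point is within distance $Cr^{1+\beta_0}$ of $\delta re_m$, and $|\nabla h|\le1$ nearby. Hence $h(\delta re_m)\ge-Cr^{1+\beta_0}$. Symmetrically, $\tilde h(\delta re_m)\le Cr^{1+\beta_0}$, and \eqref{eq:gap} follows.

Let $\mathsf A_0=\Psi_{pp}(0,0,0)$, in the notation of (I4). There is $c_1>0$ such that every positive solution of $\dive(\mathsf A_0\nabla v)=0$ in $\{x_m>0\}$ satisfies
\begin{equation}\label{eq:linearhopf}
v(\sigma e_m)\ge c_1\sigma\,v(e_m)\qquad\text{for }0<\sigma\le1.
\end{equation}
This follows from the Harnack inequality in $B_{1/2}(e_m)$ and the classical Hopf barrier in $B_1(e_m)\setminus B_{1/2}(e_m)$. Fix $\sigma\in(0,1)$ with $\sigma^{\beta_0/2}<c_1$.

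Suppose that $w(te_m)>0$ for all small $t$. Then there are $t_j\to0$ with
\[
w(\sigma t_je_m)\le\sigma^{1+\beta_0/2}\,w(t_je_m),
\]
because otherwise iteration would contradict \eqref{eq:gap}. The functions $w(t_j\,\cdot)/w(t_je_m)$ solve equations of the form \eqref{eq:two} on domains exhausting $\{x_m>0\}$. On compact sets, the leading coefficients converge uniformly to $\mathsf A_0$, and the other coefficients are $O(t_j^\alpha)$ because $G\in\cG(\kappa)$. By (I4) and the Caccioppoli inequality, a subsequence converges locally uniformly and weakly in $W^{1,2}_{\rm loc}$ to a positive solution $v$ of $\dive(\mathsf A_0\nabla v)=0$. It satisfies $v(e_m)=1$ and $v(\sigma e_m)\le\sigma^{1+\beta_0/2}<c_1\sigma$, contrary to \eqref{eq:linearhopf}. So $w(te_m)=0$ for arbitrarily small $t$, which proves the claim.

\step{Step two: $Z$ is a graph.} Given $\eps>0$, a dilation and \eqref{eq:pinch} allow us to assume that
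\begin{equation}\label{eq:eps}
G\in\cG(\eps),\qquad E\subset\{\theta<\eps\},\qquad E'\supset\{\theta<-\eps\}\qquad\text{in }\cX_1.
\end{equation}
Then $|\theta|\le\eps$ on $Z$. We claim that there is $c>0$ such that the following holds for all small $\eps$. If $x\in Z\cap\cX_{3/4}$ and $\rho=\rho(x)$, then in $\bB_{c\rho}(x)$ both $E$ and $E'$ are the subgraph of one function $h$ on $B_{c\rho}(x')$, with
\begin{equation}\label{eq:interiorest}
|\nabla h|\le1,\qquad[\nabla h]_{C^{0,\gamma}}\le\rho^{-\gamma}.
\end{equation}

If not, take counterexamples $E_j\subset E_j'$ and $x_j$ with $c=\eps=1/j$. Translate along $L$ and dilate so that $y(x_j)=0$ and $\rho(x_j)=1$; then $x_j\to e_m$. In $\bB_{1/5}(e_m)$, the limit of $E_j$ lies below $\{x_{m+1}=0\}$, and the limit of $(E'_j)^c$ lies above it. Both limits have $e_m$ in their closures. By Lemma \ref{lem:plane} and (I3), in a fixed neighborhood of $e_m$ the sets $E_j$ and $E_j'$ are subgraphs of ordered functions tending to $0$ in $C^{1,\gamma}$. These functions agree at $x_j'$, so they are equal by (I4). This is a contradiction, and the claim follows.

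Fix such an $\eps$ with $\eps<\min\{c/8,c_0/2,1/10\}$, and let $U=\{|y|<1/2,\ 0<x_m<1/2\}$. Two points of $Z$ over the same point of $U$ are at distance at most $4\eps\rho<c\rho$, so they coincide. The set of points of $U$ lying under a point of $Z$ is open by the claim. It is closed in $U$ because $|\theta|\le\eps$ on $Z$, and it is nonempty by Step one. Thus, over $U$, the set $Z$ is the graph of a function $h$ with $|h|\le2\eps x_m$.

\step{Step three: $h$ is $C^{1,\beta}$ up to $L$.} Let $q=(y,0)\in L$ with $|y|<1/4$, and let $\be_q$ be the excess width of $E$ centered at $q$, with the same $Q$. We have $Z\subset\overline E$ and $\tau^{1-Q}Z\subset\overline{E^c}$. Therefore the oscillation of $\theta$ on $Z\cap(q+\cX_r)$ is at most $\be_q(r)$. By \eqref{eq:eps}, $\be_q(1/4)\le2\eps\le c_0$. So Proposition \ref{prop:decay} bounds this oscillation by $Cr^{\beta_0}$ for $r\le1/4$.

It follows that $h/x_m$ has a limit $\ell(y)$ at $q$, and that
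\[
|h(\tilde x')-\ell(y)\tilde x_m|\le C\tilde x_m|\tilde x'-q|^{\beta_0},\qquad|\ell(y)-\ell(\tilde y)|\le C|y-\tilde y|^{\beta_0}.
\]
Let $x'=(y,x_m)$ with $x_m$ small. Interpolating the first inequality with \eqref{eq:interiorest} on a ball of radius $t\le cx_m$ about $x'$, we find
\[
|\nabla h(x')-\ell(y)e_m|\le Cx_m^{1+\beta_0}/t+C(t/x_m)^\gamma.
\]
The choice $t=cx_m^{1+\beta_0/2}$ makes the right side at most $Cx_m^{\beta_0\gamma/2}$. To compare $\nabla h$ at two points near $0$ at distance $d$, use \eqref{eq:interiorest} if one of them has $x_m\ge d^{1/2}$. Otherwise use the last estimate and the H\"older continuity of $\ell$. This shows that near $0$, $h$ is $C^{1,\beta}$ up to $\{x_m=0\}$ with $\beta=\beta_0\gamma/4$. It vanishes on $\{x_m=0\}$.

\step{Step four: the other side.} We return to the original coordinates, in which the integrand is $C^2$ across $\Gamma$, and work in a small neighborhood of $0$. There $M^+=\Phi(\bp Z)$ is a $C^{1,\beta}$ hypersurface with $\partial\cur{M^+}=\cur\Gamma$. If $Q=1$, then $Z=\partial E$ and $T=\cur{M^+}$, which is (i).

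Let $Q\ge2$. The sets $E\subset\tau E\subset E'$ agree near $Z$, so both $Z$ and $\tau^{-1}Z$ lie in $\partial^*E$. By Lemma \ref{lem:lift}(i), $T$ has multiplicity at least two on $M^+$, with the orientation of $M^+$. Hence $S=T-\cur{M^+}$ is a cycle with positive multiplicity on $M^+$. It is $\bF$-minimizing, since for every admissible $X$,
\[
\bF(S)+\bF(\cur{M^+})=\bF(T)\le\bF(T+X)\le\bF(S+X)+\bF(\cur{M^+}).
\]
As in Lemma \ref{lem:lift}, the coarea formula gives $S=\sum_k\partial\cur{A_k}$ without cancellation, where the sets $A_{k+1}\subset A_k$ are $F$-minimizing. By (I1), only finitely many $\partial A_k$ meet a small ball about $0$. Shrinking the ball, we may assume that all of these contain $0$. There is at least one, because $M^+\subset\spt S$.

Since $\theta^\pm_E$ are finite and $E/r\to\cC(0,Q)$, every limit of points of $\spt T_{0,r}$ as $r\to0$ lies in $\{x_{m+1}=0\}$. So along a common sequence, each of the remaining $A_k$ blows up to one of the two halfspaces bounded by this hyperplane. As the sets are ordered, it is the same halfspace for all $k$. By (I3), the $\partial A_k$ are ordered $C^{1,\gamma}$ graphs through $0$, and by (I4) they coincide. Thus near $0$ we have $S=N\cur M$, where $N\ge1$ and $M$ is a minimizing $C^{1,\gamma}$ hypersurface containing $M^+$ with the same orientation. With $M^-=M\setminus\overline{M^+}$, we obtain $T=(N+1)\cur{M^+}+N\cur{M^-}$, which is (ii).
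\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:connected}]
By Theorem \ref{thm:A}, each of the two alternatives holds on an open subset of $\Gamma$, so one of them holds on all of $\Gamma$. Suppose it is (ii). Then every point of $\spt T$ lies on the boundary of a locally $F$-minimizing set $A$ with $\partial A\subset\spt T$. At a point of $\spt T$ farthest from the origin, $|x|^2$ has a local maximum on $\overline A$ or on $\overline{A^c}$. This contradicts the local statement of Lemma \ref{lem:saddle} with $\kappa=\lambda=0$. For $m=2$ and smooth $F$, there are no interior singularities by \cite{SSA}.
\end{proof}

\section{Flatness of all blowups}

In this section $T$ is as in Theorem \ref{thm:B}, with the boundary straightened as in Section \ref{sec:straight}. After a dilation, Lemma \ref{lem:lift} provides a lift $E$. The value of $\alpha$ is now irrelevant, and we take $\alpha=1/2$.

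\subsection{The width at a single scale}
For a set $A$ as in (I1), put
\[
a_A(r)=\sup_{A\cap K_r}\theta,\qquad b_A(r)=\inf_{A^c\cap K_r}\theta.
\]
By Lemma \ref{lem:lift}(iii), $W(r)=a_E(r)-b_E(r)$ is finite and nonnegative for $r\le1$.

A \emph{limit} will mean a limit $E_\infty$ of sets $E_j=\tau^{k_j}E/r_j$, where $k_j\in\Z$ and the radii $r_j\to0$ are dyadic. By (I2), every such sequence has a convergent subsequence, and each limit is nested and $F_0$-minimizing in $\cX$. We record three facts, each of which has a counterpart for $b$ and $\theta^-$.

First, for $0<r<r'$,
\begin{equation}\label{eq:semi}
\theta^+_{E_\infty}(3r/4)-\pi/2\le a_{E_\infty}(r)\le\liminf_j a_{E_j}(r)\le\limsup_j a_{E_j}(r)\le\theta^+_{E_\infty}(r').
\end{equation}
The first inequality is Proposition \ref{prop:trap}, and the second follows from (I2). For the last, suppose $a_{E_j}(r)>t$ for infinitely many $j$. By nestedness, $E_j\cap K_r$ then has points with $t<\theta\le t+2\pi$, and these accumulate at a point of $\overline{E_\infty}\cap\cX_{r'}$.

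Second, for each integer $i\ge1$,
\begin{equation}\label{eq:almostmono}
a_E(r)\le a_E(2^ir)+\pi\qquad\text{for all sufficiently small dyadic }r.
\end{equation}
Indeed, given $r_j\to0$, choose $k_j$ and a subsequence so that $a_{E_j}(2^i)$ and $E_j$ converge. Then \eqref{eq:semi} gives $\limsup a_{E_j}(1)\le\theta^+_{E_\infty}(3\cdot2^i/4)\le\lim a_{E_j}(2^i)+\pi/2$.

Third, suppose that $a^*=\sup_{E_\infty}\theta$ is finite. By Proposition \ref{prop:sector}, every subsequential limit of $E_\infty/2^i$ as $i\to\infty$ contains $\{a^*-\pi<\theta<a^*\}$. In particular,
\begin{equation}\label{eq:blowdown}
a_{E_\infty}(2^i)\to a^*\qquad\text{as }i\to\infty.
\end{equation}

\begin{lemma}[The width cannot increase]\label{lem:upcross}
Let $r_j\to0$ be dyadic, let $N_j\ge0$ be integers, and let $\eta\in(0,2\pi)$. Suppose that for each integer $i\ge1$ we have $W(2^ir_j)\le2\pi N_j+\eta$ for all large $j$. Then
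\[
\limsup_j\big(W(r_j)-2\pi N_j\big)\le0.
\]
\end{lemma}

\begin{proof}
Otherwise $W(r_j)\ge2\pi N_j+\eta'$ along a subsequence, for some $\eta'>0$. Let $E_j^+=\tau^{k_j}E/r_j$ and $E_j^-=\tau^{N_j}E_j^+\supset E_j^+$. Write $a_j=a_{E_j^+}$ and $b_j=b_{E_j^-}$, and choose $k_j$ so that $0\le a_j(1)<2\pi$. Then, for fixed $i\geq1$ and large $j$,
\[
a_j(1)-b_j(1)\ge\eta',\qquad a_j(2^i)-b_j(2^i)\le\eta.
\]
Together with \eqref{eq:almostmono} and its counterpart, these give
\[
a_j(2^i)\le b_j(1)+3\pi\le5\pi,\qquad b_j(2^i)\ge a_j(1)-3\pi\ge-3\pi.
\]
Pass to limits $E^+\subset E^-$, and put $a^*=\sup_{E^+}\theta$ and $b^*=\inf_{(E^-)^c}\theta$. By \eqref{eq:semi},
\[
\limsup a_j(1)\le a^*\le6\pi,\qquad-4\pi\le b^*\le\liminf b_j(1).
\]
So $a^*$ and $b^*$ are finite, and $a^*-b^*\ge\eta'$. By \eqref{eq:blowdown} and \eqref{eq:semi}, also $a^*-b^*\le\eta$.

Now blow down $E^+$ and $E^-$ along a common subsequence. The blowdown of $E^+$ is nested and contains $\{a^*-\pi<\theta<a^*\}$. It lies in the blowdown of $E^-$, which misses $\{b^*<\theta<b^*+\pi\}$. Lemma \ref{lem:interval} gives $a^*-b^*\in2\pi\Z$, which is incompatible with $0<a^*-b^*<2\pi$.
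\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
All radii are dyadic until Step four.

\step{Step one: $W$ is bounded.} Otherwise, let $r_j\le1$ be the largest radius with $W(r_j)>2\pi j+\pi$. Then $r_j\to0$, and Lemma \ref{lem:upcross} with $N_j=j$ and $\eta=\pi$ gives a contradiction. Let $W_0=\sup W$.

\step{Step two: classification of the limits.} Call a limit \emph{normalized} if $0\le a_{E_j}(1)<2\pi$ for all $j$. In that case, \eqref{eq:almostmono} and its counterpart give, for fixed $i\ge1$ and large $j$,
\[
a_{E_j}(2^i)\le3\pi+W_0,\qquad b_{E_j}(2^i)\ge-\pi-W_0.
\]
By \eqref{eq:semi}, both $a^*=\sup_{E_\infty}\theta$ and $b^*=\inf_{E_\infty^c}\theta$ are finite. By Theorem \ref{thm:blowup}, $\theta^+_{E_\infty}(0+)-\theta^-_{E_\infty}(0+)$ is a nonnegative multiple of $2\pi$. Let $2\pi(Q-1)$ be its least value over all normalized limits. We claim that
\begin{equation}\label{eq:limsupW}
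\limsup_{r\to0}W(r)\le2\pi(Q-1).
\end{equation}

Fix $\eta\in(0,2\pi)$ and a normalized limit attaining the least value, with radii $r_j$. By \eqref{eq:semi} there is $i_0$ such that, for each $i>i_0$, we have $W(2^{-i}r_j)\le2\pi(Q-1)+\eta$ for all large $j$. So the inequality $W\le2\pi(Q-1)+\eta$ holds on arbitrarily long runs of consecutive, arbitrarily small radii. If it failed at arbitrarily small radii, the first failures after such runs would contradict Lemma \ref{lem:upcross}. This proves \eqref{eq:limsupW}.

For any normalized limit, \eqref{eq:blowdown}, \eqref{eq:semi}, and \eqref{eq:limsupW} now give
\[
a^*-b^*\le2\pi(Q-1)\le\theta^+_{E_\infty}(0+)-\theta^-_{E_\infty}(0+).
\]
Hence $\theta^\pm_{E_\infty}$ are constant, and $a^*-b^*=2\pi(Q-1)$. Proposition \ref{prop:sector}, applied to the constant sequence, and Lemma \ref{lem:interval} show that $E_\infty=\cC(a^*,Q)$.

\step{Step three: mass ratio bounds.} Let $\phi(r)=r^{-m}\|T\|(\bC_r)$, and let $f$ be as in \eqref{eq:u}. Since $\{u\ge k+1\}=\tau^{-k}E$, we have
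\[
b_E(r)/2\pi-1\le f\le a_E(r)/2\pi+1\qquad\text{on }\bp(K_r).
\]
So there is an integer $n$ with $|f-n|\le W_0+3$ on $\bp(K_r)$. The function $v=(|f-n|-W_0-3)_+$ thus vanishes in $\bC_r\cap\{\rho>\delta r/2\}$. Integrating along lines parallel to $e_m$ gives $\int_{\bC_r}v\le\delta r|Df|(\bC_r)$. Therefore
\[
\int_{\bC_r}|f-n|\le\delta r^{m+1}\phi(r)+C(1+W_0)r^{m+1}.
\]
Next, compare $T$ with the current obtained by replacing $f$ by $n$ in $\bC_s$. For a.e.\ $s\in(r/2,r)$, almost minimality gives
\[
\|T\|(\bC_s)\le C\Big(s^m+\int_{\partial\bC_s}|f-n|\,d\cH^m\Big),\qquad C=C(m,\Lambda).
\]
Averaging in $s$, we obtain
\begin{equation}\label{eq:massiter}
\phi(r/2)\le C_1\delta\,\phi(r)+C(1+W_0),\qquad C_1=C_1(m,\Lambda).
\end{equation}
We require $\delta\le1/(2C_1)$. Then iteration shows that $\phi$ is bounded.

\step{Step four: convergence of the currents.} Any sequence of radii is within a bounded factor of a dyadic one, and the proposed limits are cones. So it suffices to consider dyadic $r_j\to0$. By Step three and the Federer--Fleming compactness theorem, a subsequence of $T_j=T_{0,r_j}$ converges to an integer rectifiable current $S$. By Step two, we may assume that the normalized sets $E_j$ converge to some $\cC(a,Q)$. By \eqref{eq:semi}, $\theta$ is bounded on $\partial E_j$ over each compact set disjoint from $L$, uniformly for large $j$. Lemma \ref{lem:lift}(i) therefore gives
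\[
S=Q\cur{H_a}-(Q-1)\cur{H_{a+\pi}}
\]
off $L$. Since $\|S\|(L)=0$, this holds everywhere.

For the density, note that $S$ has a constant normal $\nu_0$. By $BV$ compactness, $T_j-S=-Dv_j$ with integer valued functions $v_j\to0$ in $L^1_{\rm loc}$. Along a subsequence, $\int_{\partial\bC_s}|v_j|\,d\cH^m\to0$ for a.e.\ $s$. For a.e.\ $s$, comparison of $T_j$ with $S$ in $\bC_s$ and the divergence theorem then give
\[
\limsup_j\bF_0(T_j;\bC_s)\le\bF_0(S;\bC_s),\qquad\int_{\bC_s}\nu_{T_j}\,d\|T_j\|\to\nu_0\,\|S\|(\bC_s).
\]
By ellipticity, $F_0(\nu)-DF_0(\nu_0)\cdot\nu\ge c(1-\nu\cdot\nu_0)$ on $\mathbb S^m$. Integrating against $\|T_j\|$, we find $\|T_j\|(\bC_s)\to\|S\|(\bC_s)$. With lower semicontinuity, this gives $\|T_j\|\rightharpoonup\|S\|$. As the sequence was arbitrary, the density at $0$ is $Q-\frac12$.

Finally, $\Phi(r\,\cdot)/r$ converges to the identity in $C^1_{\rm loc}$, and the masses are locally bounded. The original current therefore has the same blowups and the same density. \qed

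\end{document}
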